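\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\divv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title{A universal large-time profile for the isentropic compressible Navier--Stokes equations with far-field vacuum and large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how a viscous isentropic gas of finite mass spreads into vacuum, for weak solutions with data of arbitrary size and without symmetry. In $\R^2$, in $\R^3$, and outside a three-dimensional no-slip obstacle, every weak solution obeying the energy inequality converges to one explicit flow. This flow is a ball of uniform density $((2\mu+\lambda)/(a\gamma t))^{1/\gamma}$ whose radius grows like $t^{1/(d\gamma)}$, and it retains nothing of the data except the mass. In $\R^3$, for data with a finite first moment, we obtain an algebraic rate of convergence without using the energy inequality. In the half-plane and the half-space under Dirichlet boundary conditions, we prove the sharp rates of decay and of spreading, with no restriction on the ratio of the viscosities. The proof combines a bound on the total effect of inertia, an almost conserved quantity built from the pressure, and two extremal properties of the ball.
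\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and motivation}

Let $d\in\{2,3\}$. Let $\Omega$ be $\R^d$, the half-space $\R^d_+=\{x_d>0\}$, or a smooth exterior domain in $\R^3$. We consider
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\divv(\rho\bu)=0,\\
(\rho\bu)_t+\divv(\rho\bu\otimes\bu)+\nabla P=\cL\bu\triangleq\mu\Delta\bu+(\mu+\lambda)\nabla\divv\bu,\\
\bu|_{\partial\Omega}=\mathbf 0,\qquad(\rho,\rho\bu)|_{t=0}=(\rho_0,\rho_0\bu_0).
\end{cases}
\end{equation}
Here $\rho$ is the density, $\bu$ is the velocity, and $P=a\rho^\gamma$ with $a>0$ is the pressure. The total mass is finite, so the far-field state is vacuum. We assume throughout that
\[
\mu>0,\qquad \mu+\lambda\ge0,\qquad \gamma>1\ \text{ if }d=2,\qquad\gamma>6/5\ \text{ if }d=3,
\]
and we write $\nu\triangleq2\mu+\lambda$.

Global weak solutions for large data were constructed by Lions \cite{L98} and, for $\gamma>d/2$, by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP,F04}. Unbounded domains are treated in \cite{L98,NS}. For small energy, Hoff \cite{H95} obtained more regular weak solutions near a positive constant density. Huang--Li--Xin \cite{HLX} and Li--Xin \cite{LX} obtained classical solutions with far-field vacuum, and scaling-invariant smallness conditions in the plane were found recently in \cite{WW,XZ}. Under Dirichlet conditions, Hoff's theory was taken up by Perepelitsa \cite{P14}. Wang and Zhong \cite{WZ1} then combined a no-slip wall with far-field vacuum in the half-plane, for small energy and large $\lambda/\mu$. They also treated the whole plane and the disk \cite{WZ2,WZ3}.

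Much less is known about where the gas goes. For large weak solutions there are qualitative results on convergence to a static state, due to Feireisl and Petzeltov\'a \cite{FP}. For small energy there are upper bounds, such as the two-dimensional estimate $\|P\|_{L^r}\le Ct^{-1+1/r}$, $1<r<\infty$, of \cite{LX}. In the half-plane it is shown in \cite{WZ1} that a quarter of the mass stays within a distance of order $t\log^\alpha t$ of the origin. The size of this radius produces growing factors in the weighted inequalities of that paper, whose authors single out the lack of decay information at infinity as a main obstacle. In one dimension, Luo, Xin and Yang \cite{LXY} found the rate $t^{-1/\gamma}$ for the density in the vacuum free boundary problem. To our knowledge, in several dimensions neither the true rate of spreading nor an asymptotic profile has been identified, even for small smooth data.

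This paper settles both questions for arbitrary data in the whole space and in three-dimensional exterior domains. It settles the first one in the half-plane and the half-space.

The profile comes from the system without inertia, which also arises in the high viscosity limit \cite{D26}. Once the density is uniform on its support, that system reduces to the equation of Newtonian repulsion. For this scalar equation, expanding balls and their attracting property were studied by Lin--Zhang \cite{LZ}, Bertozzi--Laurent--L\'eger \cite{BLL} and Serfaty--V\'azquez \cite{SV}. Our contribution is to show that every weak solution of the full system \eqref{ns} is driven into this regime.

\subsection{Main results}

All functions are extended by zero outside $\Omega$. We write $\|\cdot\|_s$ for the $L^s$ norm, $s'$ for the conjugate exponent, and $B_R$ for the ball of radius $R$ about the origin. The energy, the dissipation and the effective viscous flux are
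\[
E(t)\triangleq\int\Big(\frac12\rho|\bu|^2+\frac P{\gamma-1}\Big)\dd x,\qquad
\cD(\bu)\triangleq\mu\|\nabla\bu\|_2^2+(\mu+\lambda)\|\divv\bu\|_2^2,\qquad
F\triangleq\nu\divv\bu-P.
\]
The data are assumed to satisfy
\begin{equation}\label{data}
\begin{gathered}
0\le\rho_0\in L^1\cap L^\gamma,\qquad M\triangleq\int\rho_0\dd x>0,\qquad\rho_0|\bu_0|^2\in L^1,\\
|x|\rho_0\in L^1\ \text{ if }d=2,\qquad\int\rho_0\bu_0\dd x=\mathbf0\ \text{ if }\Omega=\R^2 .
\end{gathered}
\end{equation}
The last condition only fixes a Galilean frame.

\begin{definition}\label{def}
A pair $(\rho,\bu)$ is a weak solution of \eqref{ns} if the following hold.
\begin{enumerate}
\item[(i)] $0\le\rho\in C([0,\infty);L^1)$, $P+\rho|\bu|^2\in L^\infty(0,\infty;L^1)$, $\bu\in L^2_{\rm loc}([0,\infty);H^1_{\rm loc}(\R^d))$ and $\nabla\bu\in L^2(0,\infty;L^2)$. If $d=3$, then also $\bu\in L^2(0,\infty;L^6)$ and $\rho\in L^\infty(0,\infty;L^r)$ for some $r>3/2$.
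\item[(ii)] $\rho\bu$ is weakly continuous in $L^{2\gamma/(\gamma+1)}$, the initial data are attained, and the momentum equation holds in distributions in $\Omega\times(0,\infty)$.
\item[(iii)] Let $B(\rho,t)$ be any $C^1$ function with $B(0,t)=0$ such that $B_\rho$, $\rho B_\rho-B$ and $B_t/\rho$ are bounded for bounded $t$. Then, in distributions in $\R^d\times(0,\infty)$,
\begin{equation}\label{ren}
\partial_t[B(\rho,t)]+\divv(B\bu)=B_t-(\rho B_\rho-B)\divv\bu .
\end{equation}
\end{enumerate}
The solution obeys the energy inequality if $E'+\cD(\bu)\le0$ in distributions on $(0,\infty)$.
\end{definition}

Condition (iii) follows by approximation from the usual renormalized continuity equation. The $L^r$ bound in (i) is automatic for $\gamma>3/2$. When the energy inequality holds, we identify $E$ with its nonincreasing right-continuous representative. Fatou's lemma then gives $\|P(t)\|_1\le(\gamma-1)E(t)$ for every $t>0$.

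Define $\bar\rho(t)$ and $R(t)$ by
\[
\bar\rho(t)\triangleq\Big(\frac{\nu}{a\gamma t}\Big)^{1/\gamma},\qquad\bar\rho(t)\,|B_{R(t)}|=M,
\]
and set
\[
\rho_*\triangleq\bar\rho(t)\mathbf 1_{B_{R(t)}},\qquad
\bu_*\triangleq\frac{x}{d\gamma t}\min\Big\{1,\frac{R(t)^d}{|x|^d}\Big\},\qquad
E_*(t)\triangleq\frac{aM}{\gamma-1}\,\bar\rho(t)^{\gamma-1}.
\]

\begin{theorem}\label{t1}
Let $\Omega$ be $\R^2$, $\R^3$, or a smooth exterior domain in $\R^3$, and assume \eqref{data}. Every weak solution of \eqref{ns} obeying the energy inequality satisfies, as $t\to\infty$,
\begin{gather}
t^{\frac1\gamma(1-\frac1s)}\,\|\rho(t)-\rho_*(t)\|_s\to0\qquad\text{for }1\le s\le\gamma,\label{r1}\\
t^{1-\frac1\gamma}\int_t^\infty\|\nabla\bu-\nabla\bu_*\|_2^2\dd t'\to0,\qquad\quad\frac{E(t)}{E_*(t)}\to1.\label{r2}
\end{gather}
\end{theorem}

The powers of $t$ are exactly those that make the corresponding norms of $\rho_*$ and $\nabla\bu_*$ constant. In $\R^3$ the convergence can be quantified, and the energy inequality is not needed.

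\begin{theorem}\label{t2}
Let $\Omega=\R^3$, and assume \eqref{data} and $|x|\rho_0\in L^1$. There is $c=c(\gamma)>0$ such that every weak solution of \eqref{ns} satisfies
\[
\|\rho(t)-\rho_*(t)\|_1\le Ct^{-c}\qquad\text{for }t\ge1 .
\]
\end{theorem}

The third result includes the no-slip half-plane.

\begin{theorem}\label{t3}
Let $\Omega$ be any of the domains of Subsection 1.1, and assume \eqref{data}. Let $(\rho,\bu)$ be a weak solution obeying the energy inequality. Then, for all large $t$, all measurable sets $A$ and all $K\ge1$,
\begin{gather}
C^{-1}t^{\frac1\gamma-1}\le\|P(t)\|_1\le(\gamma-1)E(t)\le Ct^{\frac1\gamma-1},\label{r3}\\
\int_A\rho(t)\dd x\le C\big(|A|\,t^{-\frac1\gamma}\big)^{1-\frac1\gamma},\qquad
\limsup_{t\to\infty}\int_{|x|>Kt^{1/(d\gamma)}}\rho(t)\dd x\le\frac CK.\label{r4}
\end{gather}
If $\Omega=\R^d_+$, there is $C_0=C_0(d,\gamma)$ such that, for $0<\delta\le1$,
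\begin{equation}\label{r5}
\limsup_{t\to\infty}\frac1M\int_{|(\bar\rho(t)/\rho)^\gamma-1|>\delta}\rho(t)\dd x\le\frac{C_0}{\delta^2}\Big(\frac\mu\nu\Big)^{1/2}.
\end{equation}
\end{theorem}

We comment on these results.

\begin{remark}
For the half-plane problem of \cite{WZ1}, \eqref{r4} gives the radius $t^{1/(2\gamma)}$ in place of $t\log^\alpha t$ and shows that this order is optimal. Neither small energy nor large $\lambda/\mu$ is required. When $\lambda/\mu$ is large, \eqref{r5} says in addition that most of the gas has density close to $\bar\rho(t)$.
\end{remark}

\begin{remark}
The theorems concern every solution in the stated class and use no particular construction. Theorem \ref{t2} applies to the large-data solutions of \cite{L98,NS}, for which only the energy inequality starting from $t=0$ is usually recorded. The differential form of the inequality is the one used in \cite{FNP,FP}, and it holds with equality for the solutions of \cite{HLX,LX}.
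\end{remark}

\begin{remark}
The limit does not depend on the initial energy or on the initial shape. It is discontinuous even when $\rho_0$ is smooth and positive everywhere, so a front always forms. Indeed, \eqref{r1} forces $t^{(1+1/d-1/s)/\gamma}\|\nabla\rho(t)\|_{L^s(\Omega)}\to\infty$ for every $s>1$, since the rescaled limit is not locally in $W^{1,s}$.
\end{remark}

\begin{remark}
We do not identify the shape of the gas in the no-slip half-space. A flat wall survives the rescaling, and so does the harmonic part of $F$ computed in \cite{WZ1}. We also do not treat planar exterior domains, and the exponent $c$ in Theorem \ref{t2} is not optimized.
\end{remark}

\subsection{Strategy of the proof}

By time $T$ the gas should occupy a volume $V=T^{1/\gamma}$, and the space-time integral of its pressure should also be of order $V$. The inertial terms, on the other hand, are either time derivatives or quadratic in the velocity. The finite total dissipation therefore controls their accumulated effect, however large the data are. Using the test functions of Lions \cite{L98}, we show that this effect is $O(V^{2/3})$ (Lemma \ref{flux}). With the energy inequality, this yields a recursion in dyadic time which gives the sharp decay rate.

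The second ingredient is the quantity $\tau=\nu/(\gamma P)$. Formally,
\[
(\partial_t+\bu\cdot\nabla)(\tau-t)=F/P .
\]
This is the damping of the density along particle paths that underlies Hoff's work \cite{H95}. Weak solutions have no particle paths, and $F$ has no pointwise bound. We use instead the renormalization $\rho\,G((\tau-t)/(\delta T))$, whose evolution involves only the integral of $F$ against a bounded function. It follows that $\tau\approx t$, that is, $\rho\approx\bar\rho(t)$, on most of the mass (Lemma \ref{values}). In particular, the pressure is asymptotically linear in the density.

Finally, we rescale in the manner of Kamin and V\'azquez \cite{KV}. Every limit starts from a point mass, is bounded by $\bar\rho(t)$, and moves by Newtonian repulsion. Among such densities the ball has the smallest second moment, and also the largest growth rate of the second moment. These two facts force the limit to be the ball. Strong convergence comes last, from the convergence of the energy.

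Section \ref{s2} contains the auxiliary inequalities and the estimate of $F$. The \emph{a priori} estimates are derived in Section \ref{s3}, and the theorems are proved in Section \ref{s4}.

\section{Preliminaries}\label{s2}

Choose $A,L,\theta>0$ with $AL^2=\nu\theta$, $aA^\gamma\theta=\nu$ and $AL^d=M$. Replacing $(\rho,\bu)$ by $(A^{-1}\rho,\theta L^{-1}\bu)(Lx,\theta t)$ changes $\mu$ into $\mu/\nu$ and reduces the problem to
\[
a=\nu=M=1,\qquad0<\mu\le1,\qquad\bar\rho(t)=(\gamma t)^{-1/\gamma}.
\]
We keep this normalization. Constants $C$ may depend on the solution, while constants $C_0$ depend only on $d$, $\gamma$ and $\Omega$. For $T\ge1$ we always write
\[
V\triangleq T^{1/\gamma},\qquad\ell\triangleq V^{1/d}.
\]

\subsection{Auxiliary results and inequalities}

Since $\|\rho\bu\|_1\le C$, the mass is conserved. Moreover, for bounded Lipschitz $\psi$,
\begin{equation}\label{lip}
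\Big|\int(\rho(t)-\rho_0)\psi\dd x\Big|\le\|\nabla\psi\|_\infty N(t),\qquad N(t)\triangleq\int_0^t\|\rho\bu\|_1\dd t'\le Ct .
\end{equation}
Hence $\int|x|\rho(t)\dd x\le C+N(t)$ if $|x|\rho_0\in L^1$. If $\Omega=\R^2$, then $\int\rho\bu\dd x=\mathbf0$ for all $t$. To see this, test the momentum equation with a cutoff at radius $n$. The viscous term is at most $C\|\nabla\bu\|_{L^2(|x|>n)}$, which tends to zero in $L^2(0,\infty)$.

In the plane we use the following consequence of \cite[Theorem B.1]{L96}. Write $\langle x\rangle=(1+|x|^2)^{1/2}$, and let $\bw_B$ be the mean of $\bw$ over $B$. For $2\le m<\infty$,
\begin{equation}\label{lions}
\int_{\R^2}|\bw-\bw_{B_1}|^m\langle x\rangle^{-3}\dd x\le C(m)\|\nabla\bw\|_2^m .
\end{equation}

\begin{lemma}\label{weight}
Let $d=2$, $L>0$, $1\le m<\infty$ and $\varepsilon>0$. Set $\cK=2+L^{-1}\int|x|\rho\dd x+L^{2(\gamma-1)}\int\rho^\gamma\dd x$. Then, for almost every $t$,
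\[
\Big(\int\rho|\bu|^m\dd x\Big)^{1/m}+|\bu_{B_L}|\le C(m,\varepsilon,\gamma)\,\cK^\varepsilon\|\nabla\bu\|_2 .
\]
\end{lemma}
\begin{proof}
By scaling we may take $L=1$. Put $\bw=\bu-\bu_{B_1}$. For large $n$,
\[
\int\rho|\bw|^m\dd x\le\Big(\int|\bw|^{mn}\langle x\rangle^{-3}\dd x\Big)^{\frac1n}\Big(\int\rho\,\big(\rho\langle x\rangle^3\big)^{\frac1{n-1}}\dd x\Big)^{1-\frac1n}\le C\|\nabla\bu\|_2^m\,\cK^{C_0/n}.
\]
Here we used \eqref{lions} and H\"older's inequality for the probability measure $\rho\dd x$. In the half-plane, $|\bu_{B_1}|\le C\|\nabla\bu\|_2$ by Poincar\'e's inequality. In the whole plane, $\bu_{B_1}=-\int\rho\bw\dd x$. The lemma follows on taking $n$ large.
\end{proof}

\begin{lemma}\label{kin}
There are $p,q\in[4,\infty)$, with $p=6$ if $d=3$ and $p\ge12$ if $d=2$, having the following property. Let $\kappa>0$ and $S(t)=\{\rho(t)\ge\kappa/V\}$. For almost every $t\le2T$,
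\[
\|\rho\bu\|_{p'}+\|\bu\|_{L^p(S(t))}\le C(\kappa)V^{1/6}\|\nabla\bu\|_2,\qquad
\big\|\rho|\bu|^2\big\|_1+\big\|\rho|\bu|^2\big\|_{q'}\le CV^{1/6}\|\nabla\bu\|_2^2 .
\]
\end{lemma}
\begin{proof}
For $d=3$, use $\|\bu\|_6\le C\|\nabla\bu\|_2$ and the bound on $\rho$ in $L^1\cap L^r$. We may assume $r\le2$, and we take $1/q'=1/r+1/3$.

For $d=2$, apply Lemma \ref{weight} with $L=1$, so that $\cK\le CT$, and with $\varepsilon$ small. Combine it with
\[
\int\rho^s|\bu|^{js}\dd x\le\Big(\int\rho^{2s-1}\dd x\Big)^{\frac12}\Big(\int\rho|\bu|^{2js}\dd x\Big)^{\frac12},\qquad
\int_{S(t)}|\bu|^p\dd x\le\frac V\kappa\int\rho|\bu|^p\dd x,
\]
where $j\in\{1,2\}$ and $1\le s\le(\gamma+1)/2$.
\end{proof}

For a density $\sigma$ and a time $t$, define the Newtonian velocity
\[
\bv[\sigma]\triangleq\bar\rho(t)^{\gamma-1}\nabla\Delta^{-1}\sigma=\frac{\bar\rho(t)^{\gamma-1}}{|\mathbb S^{d-1}|}\int\frac{x-y}{|x-y|^d}\,\sigma(y)\dd y .
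\]
Then $\bu_*=\bv[\rho_*]$, and $(\rho_*,\bu_*)$ solves the continuity equation. Put $m_*(t)\triangleq\int|x|^2\rho_*\dd x$.

\begin{lemma}\label{ball}
Let $0\le\sigma\le\bar\rho(t)$ and $\int\sigma\dd x\le1$. Then $|\bv[\sigma]|\le C_0t^{1/(d\gamma)-1}$. If $\sigma$ has compact support, then also
\begin{gather}
2\int\sigma\,x\cdot\bv[\sigma]\dd x\le m_*'(t),\label{riesz}\\
\int\big||x|^2-R^2\big|\,|\sigma-\rho_*|\dd x=\int|x|^2\sigma\dd x-m_*(t)+R^2\Big(1-\int\sigma\dd x\Big).\label{bath}
\end{gather}
\end{lemma}
\begin{proof}
The first bound follows from $|x|^{1-d}*\sigma\le|x|^{1-d}*\rho_*\big|_{x=0}\le C_0\bar\rho R$.

By symmetrization, the left side of \eqref{riesz} equals
\[
\frac{\bar\rho^{\gamma-1}}{|\mathbb S^{d-1}|}\iint\frac{\sigma(x)\sigma(y)}{|x-y|^{d-2}}\dd x\dd y .
\]
For $\sigma=\rho_*$ this is $m_*'(t)$. For $d=2$ the choice $\sigma=\rho_*$ is clearly maximal. For $d=3$, Riesz's rearrangement inequality \cite[Theorem 3.7]{LL} allows us to assume that $\sigma$ is radially nonincreasing. Its potential is then radially nonincreasing too. The bathtub principle \cite[Theorem 1.14]{LL} lets us replace first one factor $\sigma$, and then the other, by $\rho_*$.

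Finally, \eqref{bath} holds because $|x|^2-R^2$ and $\sigma-\rho_*$ have the same sign.
\end{proof}

\subsection{The boundary and the effective viscous flux}

We need a right inverse of the divergence that vanishes on $\partial\Omega$. It has the form
\[
\cB f=\Psi-\cC f,\qquad\Psi\triangleq\nabla\Delta^{-1}f,
\]
where $f$ vanishes outside $\Omega$. The correction $\cC f$ is divergence free in $\Omega$ and equals $\Psi$ on $\partial\Omega$. In $\R^d$ we take $\cC=0$.

In $\R^d_+$ we use the classical solenoidal reflection
\[
(\cC f)^j=-3\Psi^j(x',-x_d)+4\Psi^j(x',-2x_d)\quad(j<d),\qquad
(\cC f)^d=3\Psi^d(x',-x_d)-2\Psi^d(x',-2x_d).
\]
Its divergence is $-3f(x',-x_d)+4f(x',-2x_d)=0$.

In an exterior domain, fix a large ball $B_{R_0}$ and $\chi\in C_c^\infty(B_{R_0})$ with $\chi=1$ near $\R^3\setminus\Omega$. Let $\cB_1$ be the Bogovski\u\i\ operator of $\Omega_0=\Omega\cap B_{R_0}$. On elements of mean zero it is a right inverse of the divergence. For $1<s<\infty$ it is bounded from $L^s(\Omega_0)$ to $W_0^{1,s}(\Omega_0)$ and from $W^{1,s'}(\Omega_0)^*$ to $L^s(\Omega_0)$, see \cite{GHH}. Since $\divv\Psi=0$ outside $\Omega$, the function $\divv(\chi\Psi)$ has mean zero in $\Omega_0$. We put
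\[
\cC f=\chi\Psi-\cB_1\divv(\chi\Psi).
\]

\begin{lemma}\label{inv}
Let $f$ and $\mathbf g$ vanish outside a subset of $\Omega$ of measure at most $CV$. Then, with norms over $\Omega$,
\begin{gather*}
\|\cB f\|_\infty+\|\nabla\cB f\|_q\le C\ell\|f\|_\infty,\qquad\|\cB f\|_p\le CV^{1/6}\|f\|_2,\qquad\|\cB\divv\mathbf g\|_p\le C\|\mathbf g\|_p,\\
\|\nabla\cC f\|_2\le C_0\|f\|_2 .
\end{gather*}
In an exterior domain we also have $\|\nabla\cC f\|_2\le C\ell\|f\|_\infty$.
\end{lemma}
\begin{proof}
For $\nabla\Delta^{-1}$, the bounds in the first line follow from the Calder\'on--Zygmund, Hardy--Littlewood--Sobolev and H\"older inequalities, and $\|\nabla\Psi\|_2=\|f\|_2$. The reflection preserves all of these bounds.

In an exterior domain, $\|\cC f\|_{W^{1,s}}\le C\|\Psi\|_{W^{1,s}(B_{R_0})}$. Taking $s=2$ and $s=q$ gives every assertion except the one on $\divv\mathbf g$. For $f=\divv\mathbf g$, write $\divv(\chi\Psi)=\nabla\chi\cdot(\Psi-\mathbf g)+\divv(\chi\mathbf g)$ and use the bound for $\cB_1$ on $W^{1,p'}(\Omega_0)^*$.
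\end{proof}

Let $0\le t_1<t_2\le2T$. We call $f\in C([t_1,t_2];L^1)$ \emph{admissible}, with constants $\kappa$ and $A$, if
\begin{equation}\label{adm}
f_t+\divv(f\bu)=g_1+g_2\ \text{ in }\R^d\times(t_1,t_2),\qquad|f|\le1,\quad\|g_1\|_2\le A\|\nabla\bu\|_2,\quad|g_2|\le A/T,
\end{equation}
and $f,g_1,g_2$ vanish outside $S(t)=\{\rho\ge\kappa/V\}$. Note that $|S(t)|\le V/\kappa$. By \eqref{ren}, a $C^1$ function $f(\rho,t)$ is admissible if it vanishes for $\rho<\kappa/V$ and satisfies $|f|+|\rho f_\rho|+T|f_t|\le1$.

\begin{lemma}\label{flux}
For every weak solution and every admissible $f$,
\[
\Big|\int_{t_1}^{t_2}\!\!\int_\Omega\big(fF-\mu\nabla\bu:\nabla\cC f\big)\dd x\dd t\Big|\le C(\kappa,A)\,V^{2/3}.
\]
\end{lemma}
\begin{proof}
Testing the momentum equation with $\varphi=\cB f$ gives
\begin{equation}\label{weak}
\int_{t_1}^{t_2}\!\!\int\big(P\divv\varphi-\mu\nabla\bu:\nabla\varphi-(1-\mu)\divv\bu\divv\varphi\big)\dd x\dd t=I(\varphi),
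\end{equation}
where
\[
I(\varphi)\triangleq\int\rho\bu\cdot\varphi\dd x\,\Big|_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int\big(\rho\bu\cdot\varphi_t+\rho\bu\otimes\bu:\nabla\varphi\big)\dd x\dd t .
\]
This is legitimate although $P$ is only integrable. Indeed, $\varphi\in L^4\cap L^\infty$ and $\divv\varphi\in L^\infty$. Cut $\varphi$ off at infinity, split it by a partition of unity, shift the pieces meeting $\partial\Omega$ into $\Omega$, and mollify. The divergences stay bounded and converge in measure, and the other terms converge by the bounds below.

Since $\divv\varphi=f$ and $\int\nabla\bu:\nabla\Psi\dd x=\int f\divv\bu\dd x$, the left side of \eqref{weak} is minus the integral in the statement. By \eqref{adm}, $\varphi_t=\cB(g_1-\divv(f\bu))+\cB g_2$. Lemmas \ref{kin} and \ref{inv} give
\[
\|\cB(g_1-\divv(f\bu))\|_p\le CV^{1/6}\|\nabla\bu\|_2,\qquad\|\cB g_2\|_\infty\le C\ell/T .
\]
Using also $\|\rho\bu\|_1\le C$ and $\ell\le V^{1/2}$, we conclude that
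\[
|I(\varphi)|\le C\ell+C\big(V^{1/3}+\ell V^{1/6}\big)\int_0^\infty\|\nabla\bu\|_2^2\dd t\le CV^{2/3}.\qedhere
\]
\end{proof}

\section{\emph{A priori} estimates}\label{s3}

Fix a smooth nondecreasing function $b_0$ with $b_0=0$ on $(-\infty,1]$ and $b_0=1$ on $[2,\infty)$. We begin with the decay of the energy.

\begin{lemma}\label{decay}
Assume the energy inequality, and put $e(T)=TE(T)/V$. Then
\begin{equation}\label{e}
\sup_{T\ge1}e(T)\le C,\qquad\limsup_{T\to\infty}e(T)\le C_0,\qquad\int_0^T\cD(\bu)^{1/2}\dd t\le C_0V^{1/2}+C .
\end{equation}
Moreover, for $K\ge1$,
\begin{equation}\label{tail}
\int_T^{2T}\!\!\int_{\rho\ge2K/V}P\dd x\dd t\le C_0V\big(e(T)/K\big)^{1/2}+CV^{2/3}.
\end{equation}
\end{lemma}
\begin{proof}
The energy inequality gives
\begin{equation}\label{diss}
\int_T^{2T}\cD(\bu)^{1/2}\dd t\le\big(TE(T)\big)^{1/2}=\big(Ve(T)\big)^{1/2}.
\end{equation}
The function $f=b_0(V\rho/K)$ is admissible, with constants independent of $K$, and $\|f\|_2^2\le V/K$. Since $\|\divv\bu\|_2\le\|\nabla\bu\|_2$ and $\mu\le1$, both $\|\divv\bu\|_2$ and $\mu\|\nabla\bu\|_2$ are at most $\cD(\bu)^{1/2}$. Thus Lemmas \ref{inv} and \ref{flux} yield
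\[
\int_T^{2T}\!\!\int Pf\dd x\dd t\le C_0(V/K)^{1/2}\int_T^{2T}\cD(\bu)^{1/2}\dd t+CV^{2/3},
\]
and \eqref{tail} follows.

Where $\rho\le2/V$ we have $P\le C_0V^{1-\gamma}\rho$, and $TV^{1-\gamma}=V$. By Lemma \ref{kin},
\begin{equation}\label{kinetic}
\int_0^{2T}\!\!\int\rho|\bu|^2\dd x\dd t\le CV^{1/6}.
\end{equation}
Combine these facts with \eqref{tail} for $K=1$ and with $TE(2T)\le\int_T^{2T}E\dd t$. We obtain
\[
e(2T)\le C_0\big(1+e(T)^{1/2}\big)+CV^{-1/3}.
\]
As $e$ is bounded on $[1,2]$, this recursion gives the first two bounds in \eqref{e}. The third follows by summing \eqref{diss} over dyadic intervals.
\end{proof}

Next we bound the distance travelled by the gas.

\begin{lemma}\label{travel}
Assume the energy inequality. Then $N(T)\le C\ell$ for all $T\ge1$.
\end{lemma}
\begin{proof}
On $[T,2T]$ we have $\int\rho^\gamma\dd x\le CV^{1-\gamma}$, and $\int_T^{2T}\|\nabla\bu\|_2\dd t\le CV^{1/2}$ by \eqref{diss}.

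If $d=3$, interpolation with the mass gives $\|\rho\|_{6/5}\le CV^{-1/6}$. Hence
\[
N(2T)-N(T)\le C\int_T^{2T}\|\rho\|_{6/5}\|\nabla\bu\|_2\dd t\le CV^{1/3}=C\ell,
\]
and we sum over dyadic intervals.

If $d=2$, apply Lemma \ref{weight} with $L=\ell$, $m=1$ and $\varepsilon=1/2$. Since $\cK\le C(1+N(2T)/\ell)$, we get, for every $\eta>0$,
\[
N(2T)-N(T)\le C\ell\big(1+N(2T)/\ell\big)^{1/2}\le\eta N(2T)+C(\eta)\ell .
\]
Choose $\eta$ with $(1-\eta)2^{1/(2\gamma)}>1$ and iterate.
\end{proof}

The last estimate locates the values of the density. Put $\tau(\rho)\triangleq1/(\gamma\rho^\gamma)$, so that $\tau(\rho)/t=(\bar\rho(t)/\rho)^\gamma$.

\begin{lemma}\label{values}
For $T\ge1$ and $0<\delta\le1$,
\begin{equation}\label{val}
\int_{|\tau(\rho)-T|>\delta T}\rho(T)\dd x\le\int_{\tau(\rho_0)>\delta T/2}\rho_0\dd x+\delta^{-2}\omega(T),
\end{equation}
where $\omega$ can be chosen as follows.
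\begin{enumerate}
\item[(i)] If $\Omega=\R^d$, then $\omega=CV^{-1/3}$.
\item[(ii)] If $\Omega$ is exterior and the energy inequality holds, then $\omega=CV^{-1/6}$.
\item[(iii)] If $\Omega=\R^d_+$ and the energy inequality holds, then $\omega=C_0\mu^{1/2}+CV^{-1/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $G\in C_c^\infty(-1,1)$ with $0\le G\le1$ and $G=1$ on $[-\frac12,\frac12]$. For $0\le t\le2T$, set
\begin{equation}\label{Bb}
B=\rho\,G\Big(\frac{\tau(\rho)-t}{\delta T}\Big),\qquad b=\frac{\rho^{1-\gamma}}{\delta T}\,G'\Big(\frac{\tau(\rho)-t}{\delta T}\Big).
\end{equation}
Since $\rho\tau'(\rho)=-1/P$, we have $B_t=-bP$ and $\rho B_\rho-B=-b$. So \eqref{ren} becomes
\begin{equation}\label{Beq}
\partial_t[B(\rho,t)]+\divv(B\bu)=bF .
\end{equation}
On the support of $b$ we have $\tau\le3T$, that is, $\rho\ge(3\gamma)^{-1/\gamma}/V$. Therefore
\[
|b|+|\rho b_\rho|+T|b_t|\le C_0\delta^{-2}V^{-1},
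\]
and $f=\delta^2Vb/C_0$ is admissible with $\|f\|_2\le C_0V^{1/2}$. Integrating \eqref{Beq} and applying Lemma \ref{flux}, we find
\[
\Big|\int B\dd x\,\Big|_0^T\Big|\le\frac{C_0}{\delta^2V}\Big(\mu^{1/2}\sup_t\|\nabla\cC f\|_2\int_0^T\cD(\bu)^{1/2}\dd t+CV^{2/3}\Big).
\]
By Lemma \ref{inv}, the supremum is zero in case (i), at most $CV^{1/3}$ in case (ii), and at most $C_0V^{1/2}$ in case (iii). In view of \eqref{e}, the right side is at most $\delta^{-2}\omega(T)$.

At $t=0$ we have $B=\rho_0$ wherever $\tau(\rho_0)\le\delta T/2$. At $t=T$ we have $B\le\rho$, and $B=0$ wherever $|\tau(\rho)-T|>\delta T$. Conservation of mass now gives \eqref{val}.
\end{proof}

For fixed $\delta$, the first term on the right of \eqref{val} tends to zero as $T\to\infty$, by dominated convergence.

\section{Proof of the theorems}\label{s4}

\begin{proof}[Proof of Theorem \ref{t3}]
The upper bound in \eqref{r3} is contained in \eqref{e}. With H\"older's inequality it gives the first bound in \eqref{r4}. Apply \eqref{lip} at time $T$ to $\psi=\min\{|x|/(K\ell),1\}$ and use Lemma \ref{travel}. This gives
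\begin{equation}\label{tight}
\int\min\Big\{\frac{|x|}{K\ell},1\Big\}\rho(T)\dd x\le\int\min\Big\{\frac{|x|}{K\ell},1\Big\}\rho_0\dd x+\frac CK,
\end{equation}
and the second bound in \eqref{r4} follows. In particular, for large $K$ and $T$, half of the mass lies in $B_{K\ell}$. H\"older's inequality on this ball gives the lower bound in \eqref{r3}. Finally, \eqref{r5} is case (iii) of Lemma \ref{values}, written in the original variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Define
\[
\rho_T(y,s)=V\rho(\ell y,Ts),\qquad\bu_T(y,s)=\frac T\ell\,\bu(\ell y,Ts),\qquad E_T(s)=\frac TV E(Ts).
\]
This rescaling leaves $\rho_*$, $\bu_*$ and $E_*$ unchanged. The pair $(\rho_T,\bu_T)$ solves the continuity equation in $\R^d$. In $\ell^{-1}\Omega$ it also satisfies
\begin{equation}\label{resc}
\frac{\ell^2}{VT}\Big(\partial_s(\rho_T\bu_T)+\divv(\rho_T\bu_T\otimes\bu_T)\Big)+\nabla\rho_T^\gamma=\cL\bu_T .
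\end{equation}
Let $J$ denote any compact interval in $(0,\infty)$, and let $T\to\infty$.

\emph{Step 1. Compactness.}
By Lemma \ref{decay}, $\rho_T$ is bounded in $L^\infty(J;L^1\cap L^\gamma)$ and $\nabla\bu_T$ is bounded in $L^2(J;L^2)$. For $d=3$, it follows that $\bu_T$ is bounded in $L^2(J;L^6)$. For $d=2$, Lemmas \ref{weight} and \ref{travel} give, on $J$,
\begin{equation}\label{2d}
\|\sqrt{\rho_T}\,\bu_T\|_2+|(\bu_T)_{B_1}|\le C\|\nabla\bu_T\|_2 .
\end{equation}
In both cases $\bu_T$ is bounded in $L^2(J;H^1_{\rm loc})$ and $\rho_T\bu_T$ is bounded in $L^2(J;L^1)$. Along a subsequence we therefore have
\[
\rho_T\to\sigma\ \text{ in }C(J;L^\gamma_{\rm weak}),\qquad\bu_T\rightharpoonup\mathbf U\ \text{ in }L^2(J;H^1_{\rm loc}).
\]
Since $\gamma>2d/(d+2)$, the space $L^\gamma$ embeds compactly into $H^{-1}$ on bounded sets. Hence $\rho_T\bu_T\to\sigma\mathbf U$ in distributions, and $\sigma_s+\divv(\sigma\mathbf U)=0$.

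By \eqref{tight} no mass is lost at infinity. Together with \eqref{lip} and Lemma \ref{travel}, this gives
\begin{equation}\label{dirac}
\int\sigma(s)\dd y=1,\qquad\int\min\{|y|,1\}\,\sigma(s)\dd y\le Cs^{1/(d\gamma)}.
\end{equation}

\emph{Step 2. The pressure.}
By Lemma \ref{values}, for all $s,\delta>0$,
\[
\int_{|\rho_T-\bar\rho(s)|>\delta}\rho_T(s)\dd y\to0 .
\]
Thus $0\le\sigma\le\bar\rho(s)$. Also, for each $K$, the function $\rho_T^\gamma-\bar\rho^{\gamma-1}\rho_T$ tends to zero in $L^1$ on the set $\{\rho_T\le K,\ s\in J\}$. For large $K$, \eqref{tail} bounds its $L^1$ norm on $\{\rho_T>K,\ s\in J\}$ by $CK^{-1/2}+o(1)$. Consequently
\begin{equation}\label{lin}
\rho_T^\gamma-\bar\rho(s)^{\gamma-1}\rho_T\to0\qquad\text{in }L^1(\R^d\times J).
\end{equation}

\emph{Step 3. The limit velocity.}
The coefficient $\ell^2/(VT)$ tends to zero. By \eqref{kinetic},
\begin{equation}\label{nokin}
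\frac{\ell^2}{VT}\int_J\!\int\rho_T|\bu_T|^2\dd y\dd s\le CV^{-5/6}.
\end{equation}
So \eqref{resc} and \eqref{lin} give $\cL\mathbf U=\bar\rho^{\gamma-1}\nabla\sigma$. In the exterior case this holds at first only for $y\ne0$. However, both sides are divergences of $L^2$ fields, and test functions vanishing near a point are dense in $\dot H^1(\R^3)$. Hence the equation holds in all of $\R^3$.

The field $\bv[\sigma]$ solves the same equation, and both gradients are in $L^2$. Therefore $\mathbf U=\bv[\sigma]+\mathbf c(s)$. For $d=3$ we have $\mathbf c=\mathbf0$, because both fields are in $L^6$. For $d=2$, \eqref{2d} and \eqref{tight} allow us to pass to the limit in $\int\rho_T\bu_T\dd y=\mathbf0$, which gives $\int\sigma\mathbf U\dd y=\mathbf0$. Since the kernel of $\bv$ is odd, $\int\sigma\bv[\sigma]\dd y=\mathbf0$, so again $\mathbf c=\mathbf0$.

\emph{Step 4. Identification of the limit.}
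By Lemma \ref{ball}, we can fix $K$ with $|\mathbf U|\le\frac{\mathrm d}{\mathrm ds}(Ks^{1/(d\gamma)})$. Let $\Phi$ be smooth and nondecreasing, with $\Phi$ and $\Phi'$ bounded, and vanishing exactly on $(-\infty,0]$. Then
\[
\int\Phi\big(|y|-Ks^{1/(d\gamma)}\big)\,\sigma(s)\dd y
\]
is nonincreasing in $s$. By \eqref{dirac} it tends to zero as $s\to0$, so it vanishes identically. Hence $\sigma(s)$ is supported in $\{|y|\le Ks^{1/(d\gamma)}\}$.

The second moment $m(s)=\int|y|^2\sigma\dd y$ thus satisfies $m(0+)=0$. By \eqref{riesz}, $m'\le m_*'$, so $m\le m_*$. Now \eqref{bath} shows that $\sigma=\rho_*$, and therefore $\mathbf U=\bu_*$. Since the limit is unique, the whole family converges.

\emph{Step 5. Strong convergence.}
By \eqref{lin} and \eqref{nokin}, $\int_JE_T\dd s\to\int_JE_*\dd s$ for every $J$. The functions $E_T$ are nonincreasing and $E_*$ is continuous. Hence $E_T(1)\to E_*(1)$, which is the second assertion of \eqref{r2}.

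It follows that $\limsup\|\rho_T(1)\|_\gamma\le\|\rho_*(1)\|_\gamma$. Together with weak convergence, this gives $\rho_T(1)\to\rho_*(1)$ in $L^\gamma$. The masses are equal, so the convergence also holds in $L^1$. Interpolation gives \eqref{r1}.

Finally, $\cD(\bu_*)=\|\divv\bu_*\|_2^2=-E_*'$. Therefore
\[
\limsup_{T\to\infty}\int_1^\infty\cD(\bu_T)\dd s\le\lim_{T\to\infty}E_T(1)=\int_1^\infty\cD(\bu_*)\dd s .
\]
The weak convergence of $\nabla\bu_T$ in $L^2(\R^d\times(1,\infty))$ is thus strong. This is the first assertion of \eqref{r2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The energy inequality is not available here, so we do not use Lemmas \ref{decay} and \ref{travel}. The letter $c$ denotes a positive exponent depending only on $\gamma$, which may decrease from line to line. Let $T$ be large, and put $\sigma=\min\{\rho,\bar\rho(t)\}$.

\emph{Step 1. The density and the pressure.}
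For $0<h\le1$, splitting at $|x|=h^{-1/4}$ gives $\int_{\rho_0\le h}\rho_0\dd x\le Ch^{1/4}$. Hence Lemma \ref{values}(i) with $\delta=t^{-1/(12\gamma)}$ yields
\begin{equation}\label{q1}
\int_{|\tau(\rho)/t-1|>t^{-c}}\rho(t)\dd x\le Ct^{-c},\qquad\|\rho(t)-\sigma(t)\|_1\le Ct^{-c}.
\end{equation}
Let $f=b_0(V\rho/2)$ and $H(\rho)=\rho\int_0^\rho b_0(Vz/2)z^{-2}\dd z$. Then $\rho H'-H=f$ and $0\le H\le V\rho\mathbf 1_{\{\rho\ge2/V\}}$. Note that $\tau(\rho)\le T/2$ where $\rho\ge2/V$. By Lemma \ref{flux}, \eqref{ren} and \eqref{q1},
\[
\int_T^{2T}\!\!\int Pf\dd x\dd t\le\int_T^{2T}\!\!\int f\divv\bu\dd x\dd t+CV^{2/3}\le\int H(\rho(T))\dd x+CV^{2/3}\le CVT^{-c}.
\]
This controls the pressure where $\rho\ge4/V$. Using \eqref{q1} where $\rho\le4/V$, we arrive at
\begin{equation}\label{q2}
\int_T^{2T}\|P-\bar\rho^{\gamma-1}\sigma\|_1\dd t\le CVT^{-c}.
\end{equation}

\emph{Step 2. An approximate transport equation.}
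Let $T\le t_1<t_2\le2T$. Let $\psi(x,t)$ satisfy $|\nabla^j\psi|\le C\ell^{-j}$ for $j\le2$ and $|\partial_t\nabla^j\psi|\le CT^{-1}\ell^{-j}$ for $j\le1$. We claim that
\begin{equation}\label{q3}
\int\rho\psi\dd x\,\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\sigma\big(\psi_t+\bv[\sigma]\cdot\nabla\psi\big)\dd x\dd t+O(T^{-c}).
\end{equation}
Take $B$ and $b$ from \eqref{Bb} with $\delta=1/2$. On their supports $\rho$ is comparable to $1/V$, and $\|B-\rho\|_1\le CT^{-c}$ by \eqref{q1}. From \eqref{Beq},
\begin{equation}\label{q4}
\int B\psi\dd x\,\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\big(B\psi_t+B\nabla\psi\cdot\bu+\psi bF\big)\dd x\dd t .
\end{equation}
Up to constant factors, $V\psi b$ and the components of $\mathbf f\triangleq V\ell B\nabla\psi$ are admissible. Indeed, the extra terms created by $\psi$ in \eqref{adm} are bounded by $C(T^{-1}+\ell^{-1}|\bu|)$ on $S(t)$, and $\|\bu\|_{L^2(S(t))}\le C\ell\|\bu\|_6$. So the last term in \eqref{q4} is $O(V^{-1/3})$ by Lemma \ref{flux}.

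For the middle term, use \eqref{weak} with $\varphi=\cL^{-1}\mathbf f$. Here $\cL^{-1}$ is convolution with the fundamental solution of $\cL$, which is homogeneous of degree $-1$. With $g_1,g_2$ as in \eqref{adm} for $\mathbf f$, we have
\begin{gather*}
\|\varphi\|_\infty+T\|\cL^{-1}g_2\|_\infty\le C\ell^2,\qquad\|\nabla\varphi\|_\infty\le C\ell,\\
\|\cL^{-1}(g_1-\divv(\mathbf f\otimes\bu))\|_6\le C\big(\|g_1\|_{6/5}+\|\mathbf f\otimes\bu\|_2\big)\le C\ell\|\nabla\bu\|_2 .
\end{gather*}
By Lemma \ref{kin}, $|I(\varphi)|\le C\ell^2$. Since $\cL\varphi=\mathbf f$ and $\divv\varphi=\Delta^{-1}\divv\mathbf f$, identity \eqref{weak} reads
\[
\int_{t_1}^{t_2}\!\!\int\mathbf f\cdot\bu\dd x\dd t=-\int_{t_1}^{t_2}\!\!\int P\,\Delta^{-1}\divv\mathbf f\dd x\dd t+O(\ell^2).
\]
Now $\|\Delta^{-1}\divv\mathbf f\|_\infty\le C\ell$. By \eqref{q2}, replacing $P$ by $\bar\rho^{\gamma-1}\sigma$ costs at most $CV\ell T^{-c}$. Dividing by $V\ell$, we obtain
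\[
\int_{t_1}^{t_2}\!\!\int B\nabla\psi\cdot\bu\dd x\dd t=\int_{t_1}^{t_2}\!\!\int B\nabla\psi\cdot\bv[\sigma]\dd x\dd t+O(T^{-c}).
\]
Since $|\bv[\sigma]|\le C\ell/T$, we may replace $B$ by $\rho$ on the left of \eqref{q4} and by $\sigma$ on the right. This proves \eqref{q3}.

\emph{Step 3. Confinement.}
Given $T$, put
\[
t_0=\ell^{1/2},\qquad\Lambda(t)=K_1t^{1/(3\gamma)}+\ell,\qquad\psi=b_0\big(|x|/\Lambda(t)\big).
\]
By Lemma \ref{ball}, we can fix $K_1\ge1$ so that $\Lambda'\ge|\bv[\sigma]|$. Then $\psi_t+\bv[\sigma]\cdot\nabla\psi\le0$. The function $\psi$ meets the requirements of Step 2 on each dyadic interval between $t_0$ and $T$. At time $t_0$, \eqref{lip} gives $\int\rho\psi\dd x\le Ct_0/\ell$. Summing \eqref{q3} over these intervals, we get, with $K=2(K_1+1)$,
\begin{equation}\label{q5}
\int_{|x|>K\ell}\rho(T)\dd x\le C\ell^{-1/2}+Ct_0^{-c}\le CT^{-c}.
\end{equation}

\emph{Step 4. The second moment.}
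Let $\sigma_1=\sigma\mathbf 1_{\{|x|\le Kt^{1/(3\gamma)}\}}$ and $m(t)=\int|x|^2\sigma_1\dd x$. By \eqref{q1} and \eqref{q5}, $\|\rho-\sigma_1\|_1\le Ct^{-c}$. Apply \eqref{q3} on $[T,2T]$ with $\psi=\Phi(x/\ell)$, where $\Phi\in C_c^\infty$ and $\Phi(z)=|z|^2$ for $|z|\le2K$. Replacing $\sigma$ by $\sigma_1$ costs $O(T^{-c})$. Inside $\bv$, this is seen by moving $\nabla\Delta^{-1}$ onto the bounded density $\sigma_1\nabla\psi$. Thus \eqref{riesz} gives
\[
m(2T)-m(T)\le m_*(2T)-m_*(T)+C\ell^2T^{-c}.
\]
We may assume $c<2/(3\gamma)$. Summing over dyadic intervals then yields $m(T)\le m_*(T)+C\ell^2T^{-c}$. By \eqref{bath}, at time $T$,
\[
\int\big||x|^2-R^2\big|\,|\sigma_1-\rho_*|\dd x\le CR^2T^{-c}.
\]
For $0<\eta<1$, the shell $\big||x|-R\big|\le\eta R$ contributes at most $C\eta$ to $\|\sigma_1-\rho_*\|_1$. Its complement contributes at most $CT^{-c}/\eta$. Taking $\eta=T^{-c/2}$ completes the proof.
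\end{proof}

\end{document}
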